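\documentclass[a4paper]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{corollaryx}[theoremx]{Corollary}
\numberwithin{equation}{section}

\newcommand{\IZ}{\mathbb Z}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IR}{\mathbb R}
\newcommand{\IC}{\mathbb C}
\newcommand{\IS}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\dd}{\mathfrak d}
\newcommand{\saw}[1]{(\!(#1)\!)}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title{Isotropy sets of periodic Finsler geodesic flows\\ on spheres and lens spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

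\begin{abstract}
\noindent
If all geodesics of a closed Finsler manifold are closed, its geodesic flow is a circle action. On Riemannian spheres this action is free, by work of Gromoll--Grove, Radeschi--Wilking and Dittmer. The irreversible metrics of Katok, on the other hand, have many singular orbits.

We show that Katok's examples exhibit every isotropy pattern that can occur. For a Finsler metric with all geodesics closed on a homotopy sphere of dimension at least three, or on an orientable quotient by a cyclic group, there is a Katok metric with the same lengths of closed geodesics, the same Morse indices and the same volume, whose isotropy sets have the same integral homology. The proof uses Smith theory to compare the energy filtration of the free loop space with its stable splitting.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $(M,F)$ be a closed Finsler manifold all of whose geodesics are closed. We do not assume that $F$ is reversible. By Wadsley's theorem \cite{Wa,KL} the geodesic flow $\varphi_t$ is periodic, so it defines an $\IS^1$-action on the unit tangent bundle $Y=T^1M$. Berger conjectured that this action is free if $M$ is simply connected and $F$ is Riemannian. Gromoll and Grove \cite{GG} proved this for $\IS^2$, and Radeschi and Wilking \cite{RW} for topological spheres of dimension at least four. For $\IS^3$, building on Olsen \cite{Ol}, Dittmer \cite{D1} showed that all isotropy groups have odd order and that the singular set is empty or disconnected. He then proved the conjecture in this dimension \cite{D2}.

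None of these statements survives without reversibility, because of the examples of Katok \cite{Zi}. The natural question is then whether anything can happen that does not already happen in these examples. We answer it for the isotropy sets, in all dimensions $n\ge3$ and for all orientable cyclic quotients of homotopy spheres.

Let $\Gamma$ be a finite cyclic group, possibly trivial, acting freely on $M$ by isometries. For $x=(g,t)\in\Gamma\times\IR$ put
\[
Y^x=\{v\in Y:\varphi_t(v)=gv\}.
\]
For $t>0$ this set parametrizes the closed geodesics of length $t$ in $M/\Gamma$ in the homotopy class $g$. The sets $Y^{(1,t)}$ are the isotropy sets of the flow on $Y$.

To describe the models, let $r=\lfloor (n+1)/2\rfloor$ and view $\IS^n$ in $\IC^r$ or $\IC^r\oplus\IR$. A \emph{Katok datum} consists of integers $d$ and $0<a_1,\dots,a_r<d$ and injective homomorphisms $\theta_1,\dots,\theta_r:\Gamma\to\IR/\IZ$. If $n$ is even, we require that $d$ is even and $\Gamma$ is trivial. Let $X_i$ generate the rotation of the $i$-th factor $\IC$, and let $\Gamma$ act on this factor by $\theta_i$. The \emph{Katok metric} of the datum has the dual norm $\pi d|p|+\pi\sum_i(2a_i-d)\,p(X_i)$. The map $(y,p)\mapsto |p|y-\sqrt{-1}\,p$ identifies $T^*\IS^n\setminus0$ with the nonzero null vectors in $\IC^{n+1}$. There $g^{-1}\varphi_t$ acts linearly, with the characters
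\[
\psi_i(x)=a_it-\theta_i(g),\qquad \psi_i^*(x)=(d-a_i)t+\theta_i(g),\qquad\text{and, for even $n$,}\quad \psi_0(x)=dt/2 .
\]
Let $m(x)$ be the number of these $n+1$ characters that vanish at $x$ in $\IR/\IZ$. In the model, $Y^x$ is $\IS^{2m(x)-1}$ if $dt\notin\IZ$ and $T^1\IS^{m(x)-1}$ if $dt\in\IZ$. Here $\IS^{-1}$, $T^1\IS^{-1}$ and $T^1\IS^0$ are empty. We write $[\,\cdot\,]$ for the indicator of a condition.

\begin{theoremx}\label{thmA}
Let $M$ be a homotopy sphere of dimension $n\geq3$ with a Finsler metric all of whose geodesics are closed, scaled so that $\varphi_1=\mathrm{id}$. Let $\Gamma$ be a finite cyclic group acting freely by orientation preserving isometries. Then there is a Katok datum such that the following holds for all $x=(g,t)$ with $t>0$.
\begin{enumerate}
\item[(i)] $Y^x$ has the integral homology of $\IS^{2m(x)-1}$ if $dt\notin\IZ$, and of $T^1\IS^{m(x)-1}$ if $dt\in\IZ$.
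\item[(ii)] The closed geodesics parametrized by $Y^x$ have Morse index
\[
(n+1)[g=1]+2\sum_{0<s<t}\bigl(m(g,s)-[ds\in\IZ]\bigr).
\]
\item[(iii)] If $\alpha$ is the canonical contact form, then $\int_Y\alpha\wedge(d\alpha)^{n-1}$ equals $d/\prod_i a_i(d-a_i)$ for odd $n$, and $2/\prod_i a_i(d-a_i)$ for even $n$.
\end{enumerate}
These homology groups, indices and volumes are those of the Katok metric of the datum.
\end{theoremx}

In particular, the lengths of the closed geodesics of $M$ are exactly the multiples of the $2r$ numbers $1/a_i$ and $1/(d-a_i)$. Every datum is realized by its Katok metric, so the list cannot be shortened. For example, $n=d=3$ and $a_1=a_2=2$ give a connected singular set with isotropy group of order two. Thus both theorems of \cite{D1} fail for irreversible metrics. Part (iii) extends the theorem of Weinstein \cite{We} and Yang \cite{Ya} on the volume of Riemannian spheres with free geodesic flow.

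In the reversible case only the round models remain. The next statement contains the theorems on Berger's conjecture of \cite{RW,D1,D2}, none of which is used in our proofs.

\begin{theoremx}\label{thmB}
If in addition $F$ is reversible, then $a_1=\dots=a_r=d/2$. Hence all prime geodesics of $M$ have the same length, and the model of $M/\Gamma$ has constant curvature.
\end{theoremx}

In odd dimensions we obtain a statement without topological assumptions.

\begin{corollaryx}\label{corC}
Consider a closed Finsler manifold of odd dimension $n\ge3$ all of whose geodesics are closed. Then each component of each isotropy set is finitely covered by a manifold with the integral homology of a sphere or of $\IS^{2k}\times\IS^{2k+1}$ for some $k\geq1$.
\end{corollaryx}

We do not prove that the flow is conjugate to its model, and we do not treat manifolds with the cohomology of the complex, quaternionic or Cayley projective spaces.

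The closest earlier result outside Riemannian geometry is due to Mazzucchelli and Radeschi \cite{MR}. They proved that the isotropy sets of a periodic Reeb flow on a convex hypersurface in $\IR^{2n}$ are homology spheres. Like \cite{RW}, they rely on equivariant perfectness, and our route is different. We first compute the sublevel sets of the energy at integer lengths, using the loop product as Goresky and Hingston \cite{GH} do for free flows. The result differs by a single homology class from a finite part of the stable splitting of the loop space. Smith theory transfers this to all lengths, since the numbers $N/p^s$ are dense for each prime $p$. Smith theory has been used to compare different action levels by Shelukhin \cite{Sh} and by \c{C}ineli, Ginzburg and G\"urel \cite{CGG}.

This determines the homology of $Y^x$ unless $dt\in\IZ$. At the remaining times we compare $x$ with its multiples by large primes and show that the indices are symmetric about the mean index. Finally, we count orbits by Euler characteristics. The symmetry pairs the isotropy orders $a$ and $d-a$, and this forces all the counts to be nonnegative.

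\section{Preliminaries}

\subsection{Geodesic flow}

We keep the assumptions of Theorem \ref{thmA}. If $n$ is even, $\Gamma$ is trivial by the Lefschetz theorem. Homology has integer coefficients unless stated otherwise, and $\IZ_q=\IZ/q\IZ$. From now on $x=(g,t)$ has $t>0$, and $qx=(g^q,qt)$.

The set $Y^x$ is empty unless $t$ lies in a discrete set of rational numbers. Its components are closed contact submanifolds, so they are orientable and of odd dimension. We call $x$ and $x'$ \emph{associated} if they generate the same subgroup of $\Gamma\times\IR/\IZ$. In this case $Y^x=Y^{x'}$. For an integer $N>t$ we call $\bar x=(g^{-1},N-t)$ a \emph{mirror} of $x$. It is associated to $x$.

\subsection{Free loop space}

Let $\Lambda_g$ be the space of $H^1$-curves $\gamma:\IR\to M$ with $\gamma(s+1)=g\gamma(s)$, and let $\Lambda=\Lambda_1$. Put
\[
E(\gamma)=\int_0^1F(\dot\gamma)^2\,ds,\qquad \Lambda_g^t=\{\gamma\in\Lambda_g:E(\gamma)<t^2\}.
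\]
We call $t$ \emph{regular} if $Y^{(g,t)}=\emptyset$, and write $t^\pm=t\pm\varepsilon$ with $\varepsilon>0$ small. The set $\Lambda_g^{0^+}$ is empty for $g\neq1$. For $g=1$ it is equivalent to $M$, which is a retract of $\Lambda$.

The group $\IZ_q$ acts on $\Lambda_{g^q}$ by $\gamma\mapsto g^{-1}\gamma(\cdot+1/q)$. The fixed set of $\Lambda_{g^q}^{qt}$ is a copy of $\Lambda_g^t$.

As usual in Finsler geometry, Morse theory is carried out in spaces of broken geodesics, where $E$ is smooth near the nonconstant critical points \cite{Ra}. In particular, regular sublevel sets are equivariantly equivalent to finite complexes for the finite groups that occur below.

\subsection{Critical manifolds of the energy functional}

The critical set of $E$ on $\Lambda_g$ at the level $t^2$ is $Y^x$. The linearized Poincar\'e maps have finite order, so $E$ is Morse--Bott. Since $M/\Gamma$ is orientable, Bott's iteration theory \cite{Bo,Lo,Li} takes the following form. Let $\gamma$ be a closed geodesic of $M/\Gamma$. There are rational numbers $\rho_1,\dots,\rho_{n-1}$ such that its Poincar\'e map is conjugate to the sum of the rotations by $2\pi\rho_l$ and
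\begin{equation}\label{bott}
\ind(\gamma^q)=\sum_l\bigl(2\lceil q\rho_l\rceil-1\bigr).
\end{equation}
Moreover, for $\theta\in\frac1q\IZ$ the character $\theta$ of $\IZ_q$ occurs in the complexified negative space of $\gamma^q$ with multiplicity
\begin{equation}\label{bott2}
\sum_l\beta_\theta(\rho_l),\qquad\text{where}\quad\beta_\theta(y)=\lceil y+\theta\rceil+\lceil y-\theta\rceil-1 .
\end{equation}

For $x=(1,1)$ the $\rho_l$ are integers and $Y^x=Y$ is connected. So its index is $\mu-(n-1)$ for an even integer $\mu\geq n-1$, and $2\sum_l\rho_l=\mu t$ for every closed geodesic of length $t$. Define the \emph{type} of an integer $i$ to be the residue of $i-(n-1)$ modulo $2$. Let $S$ be a component of $Y^x$. Applying \eqref{bott} to the underlying prime geodesic, we see that $\ind_xS$ has type $0$, as in \cite{Wi}, and that
\begin{gather}
\ind_xS>\mu t-(n-1)\quad\text{if }S\neq Y,\label{indlow}\\
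\ind_{(g,t+1)}S=\ind_xS+\mu,\qquad \ind_{\bar x}S=N\mu+1-(\ind_xS+\dim S).\label{indsym}
\end{gather}
Morse--Bott theory gives
\[
L(x):=H_*(\Lambda_g^{t^+},\Lambda_g^{t^-})\cong\bigoplus_{S}H_{*-\ind_xS}(S;o_S),
\]
where $o_S$ is the orientation system of the negative bundle. We denote by $b_S\in L(x)$ the class of one negative disc over $S$. The lowest degree in which $S$ contributes modulo $2$ has type $0$, and the highest has type $1$.

\subsection{The stable splitting of the free loop space}

Let $\cC$ be the space of finite families of disjoint closed arcs in $\IS^1$ with labels in $\IS^{n-1}$, where arcs labelled by the base point are deleted. Such a family defines a loop in $\IS^n=\Sigma\IS^{n-1}$, which on each arc runs through the meridian given by the label. The resulting $\IS^1$-map $\cC\to\Lambda\IS^n$ is a weak equivalence \cite{Mc,Boe}. On $\IZ_q$-fixed sets it is the same map for the circle $\IS^1/\IZ_q$.

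Let $\cC_j$ consist of the families with at most $j$ arcs, and put $D_0=\IS^0$ and $D_j=\cC_j/\cC_{j-1}$. For $j\ge1$ the space of $j$ unlabelled arcs is equivalent to $\IS^1/\IZ_j$. The space $D_j$ is the Thom space of a bundle over it, whose monodromy permutes $j$ copies of $\IR^{n-1}$ cyclically. So $D_j$ has two cells $f_0,f_1$ of dimensions $c=j(n-1)$ and $c+1$. The boundary of $f_1$ is $0$ if $c$ has type $0$, and $2f_0$ if $c$ has type $1$. In the first case
\begin{equation}\label{delta}
\Delta f_0=\pm jf_1,
\end{equation}
where $\Delta$ is the operator of degree one given by the circle action. Put $W_k=D_0\vee\dots\vee D_k$. Its $\IZ_q$-fixed set is $W_{\lfloor k/q\rfloor}$. Homology of pointed spaces is reduced.

We need an equivariant form of the James--Hopf maps \cite{CMT,Boe,CC}. Let $V$ be an orthogonal representation of $\IS^1$. Suppose that to each family $\xi$ of at most $k$ disjoint arcs an open ball $B(\xi)\subset V$ is assigned, continuously and equivariantly. Suppose also that distinct subfamilies of one family of disjoint arcs always have disjoint balls. The \emph{collapse map}
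\[
\sigma:\IS^V\wedge\cC_+\longrightarrow\IS^V\wedge W_k
\]
is defined as follows. If $v\in B(\xi)$ for a subfamily $\xi$ of $\zeta$, then $(v,\zeta)$ goes to $v\in \overline{B(\xi)}/\partial B(\xi)\cong\IS^V$ together with the labelled family $\xi$. All other points go to the base point.

\begin{lemma}\label{collapse}
Collapse maps exist for every $k$. They induce isomorphisms $H_i(\cC)\to H_i(W_k)$ for $i\leq k(n-1)+1$, with any coefficients. On $\IZ_q$-fixed sets they restrict to collapse maps for $\lfloor k/q\rfloor$.
\end{lemma}

\begin{proof}
Send a multiset of $j\le k$ points of $\IS^1\subset\IC$ to $(j,p_1,\dots,p_k)\in V=\IR\oplus\IC^k$, where the $p_i$ are the power sums. This map is injective and equivariant. Centre $B(\xi)$ at the image of the midpoints of $\xi$. Consider the multisets of the same size that miss the interior of some arc of $\xi$. Their image is compact and has positive distance $\ell$ from the centre. The radius $\frac13\min(1,\ell)$ has the required property.

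The map $\sigma$ sends $\cC_j$ to $W_j$ for $j\leq k$, and the induced self-map of $\IS^V\wedge D_j$ is homotopic to the identity. Hence $H_*(\cC_k)\to H_*(W_k)$ is an isomorphism. The second claim follows, because $H_i(\cC_k)\to H_i(\cC)$ is onto for $i<(k+1)(n-1)$ and $n\geq3$. Finally, if $v$ and $\zeta$ are fixed by $\IZ_q$ and $v\in B(\xi)$, then $\xi$ is fixed as well, since the balls are disjoint.
\end{proof}

The space $\Lambda_g$ is the space of sections of the mapping torus of $g$. As $g$ has degree one, this bundle is fibre homotopy equivalent to $\IS^1\times\IS^n$. This gives an equivalence $\Lambda_g\to\Lambda\IS^n$. Pulling back to the $q$-fold cover of the circle gives a $\IZ_q$-map $\Lambda_{g^q}\to\Lambda\IS^n$ that is an equivalence on all fixed sets. For $g=1$ we can choose an $\IS^1$-map. In particular, $H_*(\Lambda_g)\cong\bigoplus_jH_*(D_j)$, and all Betti numbers of $\Lambda_g$ over any field are at most one.

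\subsection{Smith theory and an arithmetic lemma}

We use the following facts about a finite $p$-group acting on a finite complex \cite{Br,tD}. If the complex is a mod $p$ homology sphere, or is mod $p$ acyclic, then so is its fixed set. Hence an equivariant mod $p$ homology equivalence restricts to one on fixed sets. For the group $\IZ_p$, restriction to the fixed set is an isomorphism in equivariant cohomology in high degrees.

Put $\saw y=y-\lfloor y\rfloor-\frac12$ for $y\notin\IZ$ and $\saw y=0$ for $y\in\IZ$. The next lemma is classical.

\begin{lemma}\label{saw}
Let $A$ be a finite abelian group and $v$ a real function on $\mathrm{Hom}(A,\IR/\IZ)$. The function $y\mapsto\sum_\psi v(\psi)\saw{\psi(y)}$ vanishes on $A$ if and only if $v$ is even. Every odd function on $A$ is of this form.
\end{lemma}

\begin{proof}
Even $v$ clearly give zero. Conversely, suppose the function vanishes and put $s(y)=\sum_\psi v(\psi)\sin2\pi\psi(y)$. The Fourier series of $\saw\cdot$ gives $\sum_{k\ge1}s(ky)/k=0$ for all $y$. We show $s(y)=0$ by induction on the order $o$ of $y$, so that only $k$ prime to $o$ contribute. Let $\chi$ be an odd Dirichlet character modulo $o$. Multiplying the identity for $ly$ by $\bar\chi(l)$ and summing gives $L(1,\chi)\sum_l\bar\chi(l)s(ly)=0$. Since $L(1,\chi)\neq0$, the sum vanishes. For even $\chi$ it vanishes because $s$ is odd. So $s=0$, and $v$ is even. The last claim follows by counting dimensions.
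\end{proof}

\section{Periodicity of the sublevel sets}

In this section we compute the homology of the sublevel sets at integer lengths. Concatenation defines the Chas--Sullivan product $H_i(\Lambda)\otimes H_j(\Lambda_g)\to H_{i+j-n}(\Lambda_g)$. With a suitable parametrization $\sqrt E$ is additive under concatenation. So the product is also defined for sublevel sets and their pairs, adds levels, and commutes up to sign with boundary maps \cite{GH,HR}. The following adapts an argument of \cite{GH} to flows with isotropy.

\begin{prop}\label{theta}
There is a class $\Theta\in H_{\mu+n}(\Lambda^{1^+})$ such that, for regular $0<a<b\leq\infty$ and any coefficients, multiplication by $\Theta$ is an isomorphism
\[
H_*(\Lambda_g^b,\Lambda_g^a)\longrightarrow H_{*+\mu}(\Lambda_g^{b+1},\Lambda_g^{a+1}).
\]
On $L(x)$ it sends $b_S$ to $\pm b_S$.
\end{prop}

\begin{proof}
Since $Y$ is simply connected, $L(1,1)$ is infinite cyclic in its top degree $\mu+n$. By \eqref{indsym}, the nonconstant critical manifolds in $\Lambda^{1^-}$ satisfy $\ind+\dim\leq\mu+1$. So $H_{\mu+n-1}(\Lambda^{1^-})=0$, and a generator lifts to a class $\Theta$.

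By the five lemma and a direct limit it suffices to treat $(a,b)=(t^-,t^+)$. Let $S$ be a component of $Y^x$. Let $B_Y$ and $B_S$ be small negative disc bundles over $Y$ and $S$, at the levels $1$ and $t$. Evaluation $B_Y\to M$ is a submersion, so $B=B_Y\times_MB_S$ is a manifold. On the summand of $S$, multiplication by $\Theta$ is the Gysin map from $B_S$ to $B$, followed by concatenation. We may concatenate in the fixed ratio $1:t$, which embeds $B$ in $\Lambda_g$.

On $B$ we have $E\leq(t+1)^2$, with equality only on $Y\times_MS$. A curve in $Y\times_MS$ has a corner unless it lies in the diagonal copy of $S$. So the gradient flow pushes everything outside a neighbourhood of the diagonal below the critical level. The product is therefore the Thom isomorphism onto the homology of the normal bundle of $S$ in $B$, followed by the inclusion.

This normal bundle has rank $(\mu-n+1)+(n-1)+\ind_xS$, which is the index of $S$ at $(g,t+1)$. The Hessian is negative semidefinite on $TB$, and its null space in $\Lambda_g$ is $TS$. A vector of $TB$ without negative component must therefore lie in $TS$. Hence the normal bundle projects isomorphically onto the negative bundle, and the claim follows.
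\end{proof}

\begin{corollary}\label{integer}
For every integer $N\ge0$ and every field, $H_*(\Lambda_g^{N^+})\to H_*(\Lambda_g)$ is injective, and the Poincar\'e series in the variable $s$ satisfy
\begin{equation}\label{series}
P(\Lambda_g^{N^+})=P(\Lambda_g)-s^{N\mu}\bigl(P(\Lambda_g)-P(\Lambda_g^{0^+})\bigr).
\end{equation}
Moreover, $\mu=d(n-1)$ for a positive integer $d$, which is even if $n$ is even.
\end{corollary}

\begin{proof}
The map $H_*(\Lambda_g)\to H_*(\Lambda_g,\Lambda_g^{0^+})$ is onto. Multiplying by $\Theta^N$, we see that $H_*(\Lambda_g)\to H_*(\Lambda_g,\Lambda_g^{N^+})$ is onto. This gives injectivity and \eqref{series}. Modulo $2$ we have $P(\Lambda_g)=(1+s^n)/(1-s^{n-1})$, and $(1-s^\mu)P(\Lambda_g)$ is a polynomial by \eqref{series}. For $n\geq4$ the pole at a primitive $(n-1)$-th root of unity shows that $n-1$ divides $\mu$. The case $n=3$ and the parity of $d$ follow because $\mu$ is even.
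\end{proof}

From now on $d$ denotes this integer.

\section{Comparison with the stable splitting}

We now show that every regular sublevel set differs from some $W_k$ by one homology class. Replace $\Lambda_g^t$ by its homotopy pullback along $\cC\to\Lambda\IS^n$. Up to weak equivalence this changes no fixed set of a finite group, and we keep the notation. Let $Z(g,t,k)$ be the mapping cone of
\[
\IS^V\wedge(\Lambda_g^t)_+\longrightarrow\IS^V\wedge\cC_+\xrightarrow{\ \sigma\ }\IS^V\wedge W_k .
\]
We lower its homological degrees by $\dim V$, so that there is an exact sequence
\begin{equation}\label{les}
H_i(\Lambda_g^t)\to H_i(W_k)\to H_i(Z(g,t,k))\to H_{i-1}(\Lambda_g^t)\to H_{i-1}(W_k).
\end{equation}
By Lemma \ref{collapse}, the first map is the one induced by $\Lambda_g^t\subset\Lambda_g$ for $i\le k(n-1)+1$, and its target vanishes otherwise. So the Betti numbers of $Z(g,t,k)$ over any field do not depend on the choices made. With equivariant choices,
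\begin{equation}\label{fixed}
Z(g^q,qt,k)^{\IZ_q}=Z(g,t,\lfloor k/q\rfloor).
\end{equation}
For regular values these cones are equivariantly weakly equivalent to finite complexes, so Smith theory applies.

\begin{theorem}\label{sphere}
If $t$ is regular and $dt\notin\IZ$, then $Z(g,t,\lfloor dt\rfloor)$ is an integral homology sphere. Its dimension $w(g,t)$ satisfies $w(g,N^+)=N\mu+(n+1)[g=1]$ for integers $N\geq0$. The space $Z(1,N^+,Nd+1)$ is a homology sphere as well.
\end{theorem}

\begin{proof}
First let $t=N^+$ and work over a field. For $j\ge1$ the homology of $D_{j+Nd}$ is that of $D_j$, shifted by $N\mu$. Recalling that $n$ is odd if $g\neq1$, we can rewrite \eqref{series} as
\[
P(\Lambda^{N^+})=P(W_{Nd})+s^{N\mu+n}=P(W_{Nd+1})-s^{N\mu+n-1},\qquad
P(\Lambda_g^{N^+})=P(W_{Nd})-s^{N\mu}\quad(g\neq1).
\]
The homology of $\Lambda_g^{N^+}$ injects into that of $\Lambda_g$, whose Betti numbers are at most one. So all claims about $t=N^+$ follow from \eqref{les}.

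For general $t$, choose an open interval $J\ni t$ of regular values that is disjoint from $\frac1d\IZ$. Let $p$ be any prime. For a large power $q$ of $p$ there is an integer $N$ with $N/q\in J$. By \eqref{fixed}, the $\IZ_q$-fixed set of the homology sphere $Z(g^q,N^+,Nd)$ has the Betti numbers of $Z(g,t,\lfloor dt\rfloor)$. So the latter is a mod $p$ homology sphere for every $p$. Its homology is finitely generated, and the claim follows.
\end{proof}

\section{The isotropy sets at non-resonant times}

We call $x=(g,t)$ \emph{resonant} if $j=dt$ is an integer. In this case we put $c=\mu t=j(n-1)$, and the \emph{type} of $x$ is the type of $c$. Type $1$ occurs only if $n$ and $j$ are both even. Let $\eta(x)=1$ if $x$ is resonant of type $0$, and $\eta(x)=0$ otherwise. Thus
\begin{equation}\label{eta}
\eta(x)=[dt\in\IZ]-[n\text{ even}]\,[dt/2\in\IZ].
\end{equation}
In this section we describe $L(x)$ by a complex with at most four generators and settle the non-resonant case. Put
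\[
Z^\pm=Z(g,t^\pm,\lfloor dt^\pm\rfloor),\qquad Z'=Z(g,t^+,\lfloor dt^-\rfloor),\qquad w^\pm=w(g,t^\pm),\qquad \delta(x)=\tfrac12(w^+-w^-).
\]
Up to suspension by $V$ there are cofibre sequences
\begin{equation}\label{cof}
\Lambda_g^{t^+}/\Lambda_g^{t^-}\to Z^-\to Z',\qquad D_j\to Z^+\to Z',
\end{equation}
where $D_j$ is replaced by a point if $x$ is not resonant. Let $\kappa:L(x)\to H_*(Z^-)\cong\IZ$ be induced by the first map. The boundary map $\partial:L(x)\to H_{*-1}(\Lambda_g^{t^-})$ is $\kappa$ followed by the connecting map of \eqref{les}.

By \eqref{cof} and Theorem \ref{sphere}, $L(x)$ is the homology of a free complex with the generators
\begin{equation}\label{complex}
z^-,\ f_1,\ f_0,\ z^+\qquad\text{of degrees}\qquad w^-,\ c+1,\ c,\ w^+-1 ,
\end{equation}
where $f_0$ and $f_1$ are omitted if $x$ is not resonant. The differential $\dd$ sends each generator to a combination of later ones. The coefficient of $f_0$ in $\dd f_1$ is $0$ or $2$ according to the type, and $\kappa$ is the coefficient of $z^-$.

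The Euler characteristic of $L(x)$ is zero, so $w^+\equiv w^-$ modulo $2$. Starting from $0^+$, we see that all values of $w$ have type $0$. It follows that $\dd$ vanishes on the generators of type $1$. So $L(x)$ has no torsion in degrees of type $0$, and \emph{all negative bundles are orientable}.

\begin{lemma}\label{mirror}
The number $\delta(x)$ is the same for associated elements. We have $w(g,t+1)=w(g,t)+\mu$ and $w(g,t)+w(g^{-1},N-t)=N\mu+2$. Thus the reflection $i\mapsto N\mu+1-i$ takes the numbers
\[
w^-,\quad w^+-1,\quad c,\quad c+1,\quad \ind S,\quad \ind S+\dim S
\]
at $x$ to the numbers $w^+-1$, $w^-$, $c+1$, $c$, $\ind S+\dim S$, $\ind S$ at the mirror $\bar x$.
\end{lemma}

\begin{proof}
Give a class of degree $i$ the weight $-i$ if $i$ has type $0$, and $i+1$ otherwise. Two classes that cancel under $\dd$ have total weight zero. So the generators \eqref{complex} and the homology modulo $2$ have the same total weight. The indices drop out, since each component has Euler characteristic zero. If $h_i$ are the mod $2$ Betti numbers of $Y^x$, we obtain
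\[
2\delta(x)+2\eta(x)=\sum_{i\text{ odd}}(i+1)h_i-\sum_{i\text{ even}}ih_i .
\]
This proves the first claim. It also gives $\delta(1,N)=n$, and $\delta(g,N)=-1$ for $g\neq1$. Hence $w(g,t+1)-w(g,t)$ and $w(g,t)+w(g^{-1},N-t)$ do not depend on $t$. Their values at $0^+$ follow from Theorem \ref{sphere}. For the last claim use \eqref{indsym}.
\end{proof}

\begin{prop}\label{nonres}
If $x$ is not resonant, then $Y^x$ has the integral homology of $\IS^{2\delta(x)-1}$. If it is nonempty, its index is $w^-$.
\end{prop}

\begin{proof}
If $Y^x$ is empty, then $w^+=w^-$. Otherwise its homology modulo $2$ has dimension at least two, so both generators survive and $Y^x$ is connected. Its lowest degree has type $0$, so it is $w^-$, and the highest is $w^+-1$. Then $\dd=0$ for degree reasons.
\end{proof}

\begin{lemma}\label{empty}
Let $x$ be resonant. If $Y^x=\emptyset$, then $(w^-,w^+)$ is $(c+2,c)$ in type $0$ and $(c+1,c+1)$ in type $1$. Conversely, if $x$ has type $0$, $w^-\geq c+2$ and $w^+\leq c$, then $Y^x=\emptyset$.
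\end{lemma}

\begin{proof}
Work modulo $2$. If the complex is acyclic, the generator $f_i$ of type $0$ must hit $z^+$, and $z^-$ must hit the other $f_i$. This gives the degrees. In the converse, $z^-$ is the only generator of highest degree and has type $0$, while $z^+$ is the only one of lowest degree and has type $1$. So neither survives. They cannot cancel each other, and hence the complex is acyclic.
\end{proof}

\begin{lemma}\label{short}
Every closed geodesic of $M$ is longer than $1/d$.
\end{lemma}

\begin{proof}
For regular $t<1/d$, Theorem \ref{sphere} says that $\Lambda^t$ is a homology sphere. It retracts onto $M$, so $w(1,t)=n+1$. By Proposition \ref{nonres} there is no closed geodesic shorter than $1/d$, and $w^-=c+2$ at $x=(1,1/d)$.

Now consider the mirror $\bar x=(1,j/d)$ with $j=2d-1$, which has type $0$. Take a large prime $q\equiv-1$ modulo $d$ and write $qj=Nd+1$. Then $N/q=j/d-1/(qd)$. So the $\IZ_q$-fixed set of the homology sphere $Z(1,N^+,Nd+1)$ is $Z(1,(j/d)^-,j)$, which is therefore a mod $q$ homology sphere. In the cofibre sequence $D_j\to Z(1,(j/d)^-,j)\to Z^-$ the connecting map must then be nonzero. As $w^-$ has type $0$, this gives $w^-=c+2$ at $\bar x$. Hence $w^+=c$ at $x$, and $Y^x$ is empty by Lemma \ref{empty}.
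\end{proof}

\section{The isotropy sets at resonant times of type 0}

We call a resonant $x$ \emph{balanced} if $w^-+w^+=2c+2$, all components of $Y^x$ have index $w^-$, and $Y^x$ has the integral homology of $T^1\IS^{\delta(x)}$. This property passes to mirrors. It holds if $Y^x=\emptyset$, by Lemma \ref{empty}. It also holds if $Y^x=Y$, because the mod $2$ homology then lies in the degrees $c-n+1$, $c$, $c+1$, $c+n$.

Our aim is to show that every resonant $x$ is balanced. Throughout this section $x$ has type $0$ and $\emptyset\neq Y^x\neq Y$. We need two lemmas to exclude configurations that the complex \eqref{complex} would allow.

\begin{lemma}\label{galois}
Let $S$ be a component of $Y^x$. If $\kappa(b_S)\neq0$ at some element associated to $x$, then $\kappa(b_S)\neq0$ at $x$. In this case $\ind S=w^-$ and $\ind S+\dim S=w^+-1$.
\end{lemma}

\begin{proof}
Suppose $\kappa(b_S)\neq0$ at $x_0=(g_0,t_0)$, and put $j_0=dt_0$. By \eqref{indlow} the index of $S$ at $x_0$ exceeds $(j_0-1)(n-1)$. Above this degree, $W_{j_0-1}$ has no rational homology of type $0$. So \eqref{les} shows that $\partial b_S\neq0$ rationally, and hence modulo all large primes $q$. This class dies in $\Lambda_g$ for $g=g_0$, whereas $H_*(\Lambda_{g_0}^{0^+})$ injects. So it is still nonzero modulo $q$ in $H_*(\Lambda_{g_0}^{t_0^-},\Lambda_{g_0}^{0^+})$. By Proposition \ref{theta}, $\partial b_S$ is nonzero modulo $q$ at $(g_0,t_0+N)$ for all $N\geq0$. The same is then true of $\kappa(b_S)$.

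By Dirichlet's theorem we can choose $q$ such that $qx=(g_0,t_0+N)$ for some $N\ge0$. Let $\cN$ be the negative space at a point of $S$, viewed as a critical point at $qx$. Then $\cN^{\IZ_q}$ is the negative space at $x$. The negative disc gives a $\IZ_q$-map
\begin{equation}\label{discmap}
\IS^{V\oplus\cN}\longrightarrow Z^-(qx).
\end{equation}
It represents $\kappa(b_S)$ at $qx$, and its restriction to fixed sets represents $\kappa(b_S)$ at $x$. The map is a mod $q$ homology equivalence, hence so is its restriction. This proves the first claim. It follows that $\ind S=w^-$ at both $x$ and $\bar x$, and Lemma \ref{mirror} gives the rest.
\end{proof}

\begin{lemma}\label{circle}
Suppose that a component $C$ of $Y^x$ is a circle of index $c$ with $\kappa(b_C)=0$. Then $w^+=c+2$.
\end{lemma}

\begin{proof}
Let $h$ be the order of $g$, so that $\IR/h\IZ$ acts on $\Lambda_g$. We claim that $\Delta:H_c(\Lambda_g)\to H_{c+1}(\Lambda_g)$ is multiplication by $\pm hj$. For $h=1$ this is \eqref{delta}. Otherwise $n$ is odd. The $h$-fold iteration $\Lambda_g\to\Lambda$ is equivariant and is a map of fibrations over $M$. On the fibre it multiplies the generator of the polynomial ring $H^*(\Omega M;\IQ)$ by $h$. So it acts by $\pm h^j$ on $H_c$ and by $\pm h^{j-1}$ on $H_{c+1}$, and the claim follows.

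Assume $w^+\neq c+2$. Then $H_{c+1}(\Lambda_g^{t^+})\to H_{c+1}(\Lambda_g)$ is an isomorphism by \eqref{les}. Since $\partial b_C=0$, the class $b_C$ lifts to $H_c(\Lambda_g^{t^+})$. Hence $\Delta b_C$ is divisible by $hj$ in $L(x)$. On the other hand, let $1/a$ be the least period of the orbit $C$. The group $\IR/h\IZ$ winds $hta=hja/d$ times around $C$, so $\Delta b_C$ is $hja/d$ times the generator of a direct summand. Thus $d$ divides $a$, which contradicts Lemma \ref{short}.
\end{proof}

\begin{prop}\label{type0}
Every resonant $x$ of type $0$ is balanced.
\end{prop}

\begin{proof}
After passing to a mirror we may assume $w^-+w^+\leq2c+2$. Then $w^-\leq c$ by Lemma \ref{empty}. Also $w^-\leq w^+$, since otherwise $z^+$ would survive as a lowest class of type $1$.

Suppose first that $\kappa=0$. Then $\dd z^-\neq0$. For degree reasons $\dd z^-$ is a multiple of $z^+$, so $w^+=w^-\le c$. Now $z^+$ is the lowest generator and has type $1$, so it is hit modulo $2$. What remains is one class in each of the degrees $c$ and $c+1$. So $Y^x$ is a circle of index $c$, which contradicts Lemma \ref{circle}.

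Hence $\kappa\neq0$. No generator of type $0$ has degree less than $w^-$, so $L(x)$ is spanned in degree $w^-$ by classes $b_S$. Choose $S$ with $\kappa(b_S)\neq0$. By Lemma \ref{galois}, $S$ extends from degree $w^-$ to degree $w^+-1$, and $\kappa\neq0$ at $\bar x$. At $\bar x$ we have $w^+\geq c+2$, so $\dd f_0=0$. Then $\kappa\neq0$ forces $\dd z^-=0$ there. Therefore $H_*(Y^x)$ is free of rank four.

If $Y^x=S$, Poincar\'e duality gives $w^-+(w^+-1)=c+(c+1)$. The homology then lies in the degrees $0$, $\delta-1$, $\delta$, $2\delta-1$ with $\delta$ odd, so $x$ is balanced.

Otherwise $Y^x=S\sqcup C$, where $C$ accounts for the degrees $c$ and $c+1$ and is thus a circle. Suppose $w^+\neq c+2$ at $x$ or at $\bar x$. Then $\kappa(b_C)\neq0$ there by Lemma \ref{circle}, and Lemma \ref{galois} for $C$ gives $w^+=c+2$ after all. So $w^+=c+2$ at both elements, and $w^-=c$ by Lemma \ref{mirror}. Hence $Y^x$ consists of two circles of index $c$, and $x$ is balanced.
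\end{proof}

\section{Equivariant Euler classes}

It remains to treat the resonant times of type $1$, which occur only for even $n$, and to compute the volume. For both we need the equivariant cohomology of the spaces $Z$. We find it by an argument familiar from the theory of homotopy representations \cite{tD}. In this section $g=1$, and all choices are $\IS^1$-equivariant.

The number $\delta(1,t)$ depends only on the order of $t$ in $\IR/\IZ$, and it vanishes for all but finitely many orders. By M\"obius inversion there are unique integers $\nu_a$, almost all zero, with
\begin{equation}\label{nu}
\delta(1,t)=\sum_{a\geq1}\nu_a[at\in\IZ],\qquad\text{so that}\qquad w(1,T)=n+1+2\sum_a\nu_a\lfloor aT\rfloor
\end{equation}
for irrational $T>0$. Let $\IC_i$ be the representation of $\IS^1$ of weight $i$, and consider the virtual representation
\[
U_T=\sum_a\nu_a\sum_{0<i<aT}\IC_i .
\]
Put $Z=Z(1,T,\lfloor dT\rfloor)$. By \eqref{fixed} and Theorem \ref{sphere}, each fixed set $Z^{\IZ_l}$ is a homology sphere. So its reduced $\IS^1$-equivariant cohomology is free over $H^*(B\IS^1)=\IZ[u]$ on one generator $\tau_l$.

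\begin{lemma}\label{euler}
Let $k_i$ be the multiplicity of $\IC_i$ in $V+U_T$, for $i\geq1$. Then $\tau_1$ restricts to $\pm\prod_{l\nmid i}(iu)^{k_i}\,\tau_l$ on $Z^{\IZ_l}$.
\end{lemma}

\begin{proof}
By \eqref{nu}, the unshifted degree of $\tau_l$ is a constant plus $2\sum_{l\mid i}k_i$. For large $l$ the sublevel set $\Lambda^{T/l}$ retracts onto $M$, and the inclusions between the corresponding fixed sets are equivalences. Let $\epsilon_l\in\IZ$ be the coefficient of the restriction of $\tau_l$ to the fixed set of a large multiple of $l$. It suffices to show that $\epsilon_l=\pm\prod_{l\mid i}i^{k_i}$.

Let $p$ be a prime with valuation $v_p$. View $Z^{\IZ_l}$ as a space with an action of $\IS^1/\IZ_l$, whose universal class pulls back to $lu$. Then $\tau_l$ restricts to $\lambda(lu)^k\tau_{pl}$, where $\lambda\in\IZ$ and $k=\sum_{l\mid i,\,pl\nmid i}k_i$. Localization for the subgroup of order $p$ in $\IS^1/\IZ_l$ shows that $p\nmid\lambda$. Applying this to $l,pl,p^2l,\dots$ gives
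\[
v_p(\epsilon_l)=\sum_{s\geq0}v_p(p^sl)\sum_{p^sl\mid i,\ p^{s+1}l\nmid i}k_i=\sum_{l\mid i}k_iv_p(i).\qedhere
\]
\end{proof}

\begin{prop}\label{type1}
Every resonant $x$ of type $1$ is balanced.
\end{prop}

\begin{proof}
Let $x=(1,t)$ with $Y^x\neq\emptyset$. Since $\dd f_1\neq0$, the rank of $L(x)$ is at most two. So $S=Y^x$ is a connected rational homology sphere. The cycle $b_S$ must involve $z^-$, so $\ind S=w^-$. The same holds at all multiples and mirrors of $x$. Hence $\ind S+\dim S=w^+-1$, and in particular $w^-<w^+$.

If $\dd=0$ modulo $2$, then $w^-<c<c+1<w^+-1$, and Poincar\'e duality gives $w^-+w^+=2c+2$. The only differential is $\dd f_1=2f_0$. So $S$ has the homology of $T^1\IS^\delta$ with $\delta$ even, and $x$ is balanced.

Otherwise exactly one of the following holds.
\begin{itemize}
\item $w^-=c+1$ and $\dd z^-$ is an odd multiple of $f_0$. Then $\kappa(b_S)=\pm2$.
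\item $w^+=c+1$. Then $\dd z^-=0$ and $\kappa(b_S)=\pm1$.
\end{itemize}
Passing to a mirror exchanges the two cases. There are arbitrarily large primes $q$ for which $qx$ is a mirror of $x$. So we reach a contradiction once we show that
\begin{equation}\label{cong}
\kappa_{qx}(b_S)\equiv\pm\kappa_x(b_S)\pmod q\qquad\text{for all large primes }q.
\end{equation}

Take $\gamma\in S$ of length $t$, with the numbers $\rho_l$ of \eqref{bott}. For all $k\geq1$ we have $\ind(\gamma^k)=w(1,(kt)^-)$, that is,
\[
\sum_l(2\lceil k\rho_l\rceil-1)=n+1+2\sum_a\nu_a(\lceil kat\rceil-1).
\]
Insert $2\lceil y\rceil-1=2y-2\saw y-[y\in\IZ]$. Comparing the terms that are linear in $k$, and then those that are periodic and odd in $k$, gives
\[
\sum_l\rho_l=\sum_a\nu_aat,\qquad \sum_l\saw{k\rho_l}=\sum_a\nu_a\saw{kat}.
\]
By Lemma \ref{saw}, the signed measure on $\IQ/\IZ$ with mass $1$ at each $\rho_l$ and mass $-\nu_a$ at each $at$ is even. Let $q$ exceed all denominators, and let $\theta\in\frac1q\IZ\setminus\IZ$. At these points and their negatives we have $\beta_\theta(y)-2y=-\saw{y+\theta}-\saw{y-\theta}$, which is periodic and odd in $y$. Therefore
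\[
\sum_l\beta_\theta(\rho_l)=\sum_a\nu_a\beta_\theta(at).
\]
By \eqref{bott2}, the left side is the multiplicity of $\theta$ in the complexification of the negative space $\cN$ of $\gamma^q$. The right side is its multiplicity in $U_T\otimes_\IR\IC$ for $T=(qt)^-$. So $\cN$ and $U_T$ agree as real representations of $\IZ_q$, up to trivial summands.

Now pull back $\tau_1$ along the map \eqref{discmap}, and restrict it to the fixed sphere in $\IZ_q$-equivariant cohomology modulo $q$. The result is $\kappa_{qx}(b_S)$ times the Euler class of the nontrivial part of $V\oplus\cN$. We have just shown that this Euler class is $\pm\prod_{q\nmid i}(iu)^{k_i}$, which is nonzero. If we restrict first, Lemma \ref{euler} gives $\pm\kappa_x(b_S)$ times the same class. This proves \eqref{cong}.
\end{proof}

\begin{prop}\label{volume}
We have $\int_Y\alpha\wedge(d\alpha)^{n-1}=\prod_aa^{-\nu_a}$.
\end{prop}

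\begin{proof}
Consider \eqref{cof} at $x=(1,1)$, where $w^-=\mu-n+1$ and $w^+=\mu+n+1$. Let $K=\Lambda^{1^+}/\Lambda^{1^-}$, a Thom space over $Y$ with Thom class $\tau_K$. Let $\tau^\pm$ be the generators for $Z^\pm$, and pass to real coefficients.

The equivariant cohomology of $D_d$ vanishes above degree $\mu$, so $\tau^+$ is the restriction of an equivariant class $\tau'$ on $Z'$. For large $l$, the maps $Z^\pm\to Z'$ are equivalences on $\IZ_l$-fixed sets. Since $U_{1^+}-U_{1^-}=\sum_a\nu_a\IC_a$, Lemma \ref{euler} gives
\[
\tau'|_{Z^-}=\pm u\cdot\lambda u^{n-1}\tau^-,\qquad\lambda=\prod_aa^{\nu_a}.
\]
For degree reasons in \eqref{cof}, $\tau^-$ pulls back to $\pm\tau_K$. Likewise, the ordinary class underlying $\tau'$ is the coboundary of $\omega\tau_K$, where $\omega$ generates $H^{2n-1}(Y;\IZ)$. The standard chase through the exact sequence of $K\to Z^-\to Z'$ and the three Gysin sequences now shows that the Gysin connecting map sends $\omega\tau_K$ to $\pm\lambda u^{n-1}\tau_K$. So on $Y$ it sends $\omega$ to $\pm\lambda u^{n-1}$.

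This connecting map is integration over the circle, and $\alpha$ is a connection form. It therefore sends $\alpha\wedge(d\alpha)^{n-1}$ to $\pm u^{n-1}\neq0$. The claim follows.
\end{proof}

\section{The weights of the geodesic flow}

We now know the homology of all sets $Y^x$ in terms of $\delta$. It remains to show that $\delta$ comes from a Katok datum. We do this by counting the $\Gamma$-invariant orbits of the flow.

\begin{lemma}\label{chi}
For every $x$, the set of $\Gamma$-fixed points in $Y^x/\IS^1$ has Euler characteristic $\chi(Y^x/\IS^1)=\delta(x)+\eta(x)$. This number is nonnegative, and it is even if $x$ is resonant.
\end{lemma}

\begin{proof}
Decompose $H^*(Y^x/\IS^1;\IQ)$ into cyclic $\IQ[u]$-modules. By the Gysin sequence, a summand reaching from degree $i$ to degree $i'$ contributes classes of degrees $i$ and $i'+1$ to $H^*(Y^x;\IQ)$. As $Y^x$ is contact, the top power of $u$ is nonzero on each component. Propositions \ref{nonres}, \ref{type0} and \ref{type1} now give $\chi(Y^x/\IS^1)=\delta+\eta$, together with its sign and parity.

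By the Lefschetz theorem it remains to show that $\Gamma$ acts trivially on $H^*(Y^x/\IS^1;\IQ)$. By the Gysin sequence it suffices to do this for $Y^x$. We use rational coefficients, and we may assume that $n$ is odd. The group $\Gamma$ acts trivially on the homology of $M$ and $\Omega M$, and hence on that of $\Lambda_g$. For regular $s$, the kernel of $H_*(\Lambda_g^s)\to H_*(\Lambda_g)$ has dimension at most one by Theorem \ref{sphere}. A nontrivial element of $\Gamma$ acts freely on $\Lambda_g^s$, so its Lefschetz number is $0=\chi(\Lambda_g^s)$. It therefore acts trivially on this kernel as well. Thus $\Gamma$ acts trivially on each $H_*(\Lambda_g^s)$, and hence on $L(x)$. In particular it fixes the classes $b_S$, so it preserves the components and the orientations of their negative bundles. The Thom isomorphism completes the proof.
\end{proof}

Consider a $\Gamma$-invariant orbit with least period $1/a$. There is a homomorphism $\theta:\Gamma\to\IR/\IZ$ with $gv=\varphi_{\theta(g)/a}(v)$ on this orbit. It is injective, because $\Gamma$ acts freely. We call the character $\psi(g,t)=at-\theta(g)$ of $\Gamma\times\IR/\IZ$ the \emph{weight} of the orbit. The orbit lies in $Y^x$ if and only if $\psi(x)=0$.

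Let $e_\psi$ be the compactly supported Euler characteristic of the set of invariant orbits of weight $\psi$. By Lemma \ref{short} it vanishes unless $0<a<d$. Lemma \ref{chi} gives
\begin{equation}\label{count}
\delta(x)+\eta(x)=\sum_\psi e_\psi[\psi(x)=0].
\end{equation}
Put $\psi^*(g,t)=dt-\psi(g,t)$.

\begin{prop}\label{weights}
We have $e_\psi=e_{\psi^*}\geq0$ for all $\psi$. If $\psi=\psi^*$, then $e_\psi$ is even.
\end{prop}

\begin{proof}
Put $R(x)=\frac14(w^-+w^+-2\mu t-2)$. By Lemma \ref{mirror} this is an odd function on $\Gamma\times\IR/\IZ$. As a function of $t$ it jumps by $\delta(x)$ at $x$. By \eqref{eta} and \eqref{count}, the function
\[
R(x)+\sum_\psi e_\psi\saw{\psi(x)}-\saw{dt}+[n\text{ even}]\,\saw{dt/2}
\]
has no jumps. It is affine and periodic in $t$, so it equals an odd function $Q(g)$. All resonant elements are balanced, so $R$ vanishes on the finite group $A=\Gamma\times(\frac1d\IZ/\IZ)$. Hence
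\[
\sum_\psi e_\psi\saw{\psi(x)}=Q(g)\qquad\text{for all }x=(g,t)\in A.
\]
By Lemma \ref{saw} for $\Gamma$, the function $Q$ is a combination of the functions $\saw{\theta(g)}$. These belong to the characters of $A$ with $a\equiv0$ modulo $d$. The weights with $0<a<d$ correspond bijectively to the remaining characters of $A$, and $\psi^*=-\psi$ on $A$. Lemma \ref{saw} for $A$ now gives $e_\psi=e_{\psi^*}$.

It is therefore enough to consider the weight $\psi$ of an orbit with $a\geq d/2$. Since $\theta$ is injective, $\ker\psi$ embeds in $\IR/\IZ$ and is cyclic. Let $x$ generate it. A weight that vanishes at $x$ is a positive multiple of $\psi$. As $2a\geq d$, it equals $\psi$ by Lemma \ref{short}. So $e_\psi=\delta(x)+\eta(x)\geq0$. If $\psi=\psi^*$, then $dt=2\psi(x)=0$ in $\IR/\IZ$. So $x$ is resonant, and $e_\psi$ is even by Lemma \ref{chi}.
\end{proof}

We can now prove the results stated in the introduction.

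\begin{proof}[Proof of Theorem \ref{thmA}]
At $x=(1,1)$, equation \eqref{count} gives $\sum_\psi e_\psi=n+[n\text{ odd}]=2r$. By Proposition \ref{weights}, the weights, counted with the multiplicities $e_\psi$, can be arranged in $r$ pairs $\psi_i,\psi_i^*$. Together with $d$ they form a Katok datum. By \eqref{eta} and \eqref{count}, its function $m$ satisfies
\[
\delta(x)=m(x)-[dt\in\IZ].
\]
Propositions \ref{nonres}, \ref{type0} and \ref{type1} give (i). They also show that the index is $w^-=w(g,0^+)+2\sum_{0<s<t}\delta(g,s)$, which is (ii). Part (iii) follows from \eqref{nu} and Proposition \ref{volume}.

The Katok metric of the datum satisfies (i), as explained in the introduction. We have $\sum_{0<t\leq1}\chi(Y^{(1,t)}/\IS^1)=rd$. So the homology of the sets $Y^x$ determines $d$, and then $m$. Applying what we have proved to the Katok metric therefore yields the same $d$ and $m$, and hence the same indices and volume.
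\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $a$ be the largest of the numbers $a_i$ and $d-a_i$, and suppose $a>d/2$. Then $a\nmid d$, so $Y^{(1,1/a)}$ is a nonempty homology sphere. As in \cite{RW}, we now use that reversibility extends the circle action to an action of $O(2)$.

The maps $v\mapsto-v$ and $\varphi_{1/(2a)}$ are commuting involutions of $Y^{(1,1/a)}$. The second has no fixed point by Lemma \ref{short}. No map $v\mapsto-\varphi_s(v)$ has a fixed point either, since this would give $\varphi_{s/2}(v)=-\varphi_{s/2}(v)$. So $\IZ_2\times\IZ_2$ acts freely on a homology sphere, which is impossible by a theorem of Smith \cite[Chapter III]{Br}. Hence all $a_i$ equal $d/2$, and the Katok metric is round. By Theorem \ref{thmA}(i), each $Y^{(1,t)}$ is empty or all of $Y$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
By the Bott--Samelson theorem for Reeb flows \cite{FLS}, the fundamental group is finite and the integral cohomology ring of the universal cover $M$ is generated by one element. Since $n$ is odd, $M$ is a homotopy sphere. The deck transformations preserve the orientation by the Lefschetz theorem. The preimage in $T^1M$ of the fixed set of $\varphi_t$ is the disjoint union of the sets $Y^{(g,t)}$. Apply Theorem \ref{thmA}(i) to the cyclic group generated by each $g$. As $n$ is odd, $m(x)$ is even whenever $dt\in\IZ$, and the claim follows.
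\end{proof}

\end{document}
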